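\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\renewcommand{\bar}[1]{\overline{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The pyjama problem up to logarithms}
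\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\eps^{-1}(\log \eps^{-1})^{O(1)}$ rotations of the pyjama stripe of half-width $\eps$ cover the plane. This matches the volume bound up to a power of the logarithm; the best previous upper bound was quasipolynomial in $1/\eps$. The result is a case of a covering theorem for arbitrary $\Z[i]$-periodic patterns.

A short list of rational rotations first confines the uncovered points to the vicinity of rational points. These are then covered by rotations from number fields of growing degree, in which few primes have small residue fields.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Write $\|x\|$ for the distance from $x\in\R$ to the nearest integer. The pyjama stripe of half-width $\eps$ is
\[
 E(\eps)=\{z\in\C \,:\, \|\Re(z)\|<\eps\}.
\]
Let $N(\eps)$ be the least number of rotations of $E(\eps)$ about the origin whose union is $\C$. Iosevich, Kolountzakis and Matolcsi \cite{ikm} asked whether $N(\eps)$ is always finite. After partial results of Malikiosis, Matolcsi and Ruzsa \cite{mmr}, Manners \cite{manners} proved that it is, by adapting Furstenberg's $\times2,\times3$ Theorem to a solenoid. His proof gives no bound.

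\begin{problem}[{Quantitative pyjama problem; \cite[Problem 41]{green}}]
How fast does $N(\eps)$ grow as $\eps\to0$?
\end{problem}

Comparing densities gives $N(\eps)\ge 1/(2\eps)$, and Green proposed a polynomial upper bound as a goal. Kravitz and Leng \cite{kl} proved $N(\eps)\le\exp\exp\exp(\eps^{-O(1)})$. They also record a heuristic of Manners suggesting an upper bound of order $\eps^{-1}\log\eps^{-1}\log\log\eps^{-1}$. Using recent zero-free half-planes for Hecke $L$-functions, Li \cite{li} obtained
\[
 (\pi/2+1/300)\,\eps^{-1}\le N(\eps)\le\exp\big((\log\eps^{-1})^{50000}\big)
\]
for small $\eps$. Here we prove that $\eps N(\eps)$ is at most a fixed power of $\log\eps^{-1}$.

Like all of these upper bounds, ours combines a rationality lemma with an irrational trick. We prove the lemma by a counting argument, with the number of rotations that Manners's heuristic predicts. The existing trick would then lose a power of $\eps$, so we replace it by an argument in number fields. The deepest external result used is the classical effective Chebotarev theorem.

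\section{Overview of the proof}

\subsection{Statement}

\begin{thm}\label{thm:pyjama}
There is an absolute constant $C$ such that $N(\eps)\le\eps^{-1}(\log\eps^{-1})^{C}$ for all $0<\eps\le1/10$.
\end{thm}

The proof uses only one property of the stripe.

\begin{definition}
A $\Z[i]$-periodic Borel set $V\subseteq\C$ is \emph{$p$-thick} if
\[
 \Prob\big(u/\nu+\rho e^{i\phi}\in V\big)\ge p
\]
for every non-zero $\nu\in\Z[i]$ and every $\rho\ge0$. Here $u\in\Z[i]/\nu\Z[i]$ and $\phi\in[0,2\pi)$ are uniform and independent.
\end{definition}

The case $\nu=1$ says that $V$ occupies a proportion at least $p$ of every circle about the origin. Any set of which $1/p$ rotations cover the plane must satisfy this. Integrating over $\rho$ shows that a $p$-thick set has density at least $p$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds. If $V$ is $p$-thick and $0<\delta\le\min(p,1/10)$, then at most $p^{-1}(\log\delta^{-1})^{C}$ rotations of $V+B_\delta(0)$ cover $\C$.
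\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:pyjama} given Theorem \ref{thm:main}]
It suffices to show that $V=E(\eps/2)$ is $\eps/7$-thick, since we can then take $p=\delta=\eps/7$. The variable $\Re(u/\nu)$ is uniform on $\frac1n\Z/\Z$ for some $n$. If $n\eps\ge2$, every arc of length $\eps$ contains at least $n\eps/2$ points of this group, which is enough.

Suppose $n\eps<2$. For $r>0$ the density of $r\cos\phi$ is at least $1/(\pi r)$ on $[-r,r]$. Hence $\Prob(\|r\cos\phi\|<t)\ge2t/\pi$ for $0<t\le1/2$ and $r\ge0$. Taking $r=n\rho$ and $t=n\eps/4$, we see that $\rho\cos\phi$ is within $\eps/4$ of $\frac1n\Z$ with probability at least $n\eps/(2\pi)$. When it is, $\Re(u/\nu)$ cancels the nearby multiple of $1/n$ with probability $1/n$. The total is at least $\eps/(2\pi)>\eps/7$.
\end{proof}

\begin{cor}\hspace{0pt}
\begin{enumerate}[label=(\roman*)]
\item Finitely many rotations of an open $\Z[i]$-periodic set $U$ cover $\C$ if and only if $U$ meets every circle of radius $\rho\ge0$ about the origin.
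\item Fix $1\le k<d$. The least number of rotations of $\{x\in\R^d : \|x_1\|,\dots,\|x_k\|<\eps\}$ that cover $\R^d$ lies between $(2\eps)^{-k}$ and $\eps^{-k}(\log\eps^{-1})^{Ck}$, for $\eps\le1/10$.
\end{enumerate}
\end{cor}
\begin{proof}
In (i) the condition is clearly necessary. If it holds, $U$ contains a closed disc about $0$. The union of the $\Z[i]$-translates of this disc satisfies the thickness inequality, with some $p>0$, whenever $|\nu|$ or $\rho$ is large, since large circles equidistribute modulo $\Z[i]$. For the remaining $\nu$ we have $u=0$ with probability bounded below. By compactness, finitely many further closed discs in $U$ contain a fixed proportion of each of the remaining circles. Periodizing all these discs gives a thick set $V$ with $V+B_\delta(0)\subseteq U$ for small $\delta$.

In (ii) the lower bound is by density. For the upper bound, use one of $N(\eps)$ rotations of the $(x_1,x_2)$-plane to arrange $\|x_1\|<\eps$. Then rotate the $(x_2,x_3)$-plane to arrange $\|x_2\|<\eps$, and so on.
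\end{proof}

\begin{remark}
The constant $C$ given by our proof is large. We do not reach the bound suggested by Manners's heuristic, and we prove no new lower bound.
\end{remark}

\subsection{Rational obstructions}

The following discussion is only motivation. Let $q<1/\eps$ be an odd prime, and suppose that the coordinates of a finite set of rotations lie in a ring with a homomorphism to $\F_q$. The circle $x^2+y^2=1$ over $\F_q$ misses some line through the origin. So the group generated by the rotations has a character of order $q$ that vanishes on none of them. By Kronecker's theorem this character can be approximated by $\theta\mapsto\Re(z\theta)$, and such a point $z$ is not covered.

Manners removes these obstructions with a relation $n(\zeta_1+\zeta_2)=\zeta_3$ among unit complex numbers, where $n$ is divisible by every troublesome $q$. Then $\log n\gg1/\eps$. Our rationality lemma costs about $\eps^{-1}\log n$ rotations at the precision needed to use such a relation, which is far too many.

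Instead, we use the rationality lemma only to learn that an uncovered point behaves like a torsion character plus a continuous one. We then choose a number field in which the primes dividing the order of the torsion character have large residue fields. There the obstruction disappears, and a random rotation succeeds with probability $\gg\eps$. It is not enough to treat these primes one at a time, because characters of different prime orders can be added. This is why the degree of the field has to grow.

One difficulty remains. The character may acquire new prime factors in its order when we pass to the larger field. We show that these are harmless: a character that vanishes on all the small subfields must have a large conductor.

\subsection{Relation to earlier arguments}

The division of the proof into two halves is from \cite{manners}, and the use of linear relations among irrational rotations is from \cite{mmr}. Lemma \ref{lem:few} is a counting form of an argument of Host \cite{host} and of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{blmv}. That argument was first applied to this problem in \cite{kl}, and Li \cite{li} introduced the use of one scaling prime with many mixing primes. Our sampling by random subset products follows Erd\H{o}s and R\'enyi \cite{er}. Fields of large degree also supply the unit vectors in OpenAI's disproof of the unit distance conjecture (see \cite{remarks}); there one wants many split primes, whereas we want few.

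\subsection{Layout of the paper}

Section \ref{sec:trick} states three results and deduces Theorem \ref{thm:main} from them. They are proved in Sections \ref{sec:rat}, \ref{sec:field} and \ref{sec:sample}. Appendix \ref{app} contains a Kloosterman sum bound and a sieve estimate, both of a standard kind.

\subsection{Notation}

We write $e(x)=e^{2\pi ix}$, $\mu_n$ for the $n$-th roots of unity, and $\OO_K$ for the ring of integers of $K$. All implied constants are absolute. From now on $V,p,\delta$ are as in Theorem \ref{thm:main}, and
\[
 U=V+B_\delta(0),\qquad L=\log\delta^{-1}.
\]
Decreasing $\delta$ and increasing $C$, we may assume that $\delta$ is smaller than any given absolute constant. A \emph{rotation} is a unit complex number. A set $\Theta$ of rotations \emph{misses} $z$ if $\theta z\notin U$ for all $\theta\in\Theta$. We must find $p^{-1}L^{O(1)}$ rotations that miss no point.

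\section{A new irrational trick}
\label{sec:trick}

\subsection{The three ingredients}

\begin{lemma}[Rationality lemma]\label{lem:rat}
There is $Q\ge1/\delta$ with $\log Q\ll L\log L$ such that the following holds. For every $R\ge1$ there are $D\in\Z[i]$ with $|D|\ge R$ and a set $\Theta_R\subseteq\Q(i)$ of
\[
 O\big(p^{-1}(L\log L+\log R)\big)
\]
rotations, such that every point missed by $\Theta_R$ is within distance $Q$ of $\frac{D}{q}\Z[i]$ for some integer $1\le q\le Q$.
\end{lemma}

It is essential that $Q$ does not depend on $R$.

Next we describe the fields. Let $P_1,\dots,P_J$ be distinct primes congruent to $1$ modulo $41$, and let $F_{(s)}$ be the subfield of $\Q(\mu_{P_s})$ of degree $41$. For $S\subseteq\{1,\dots,J\}$ let $F_S$ be the compositum of $\Q(\sqrt3)$ and the $F_{(s)}$ with $s\in S$, and put $K_S=F_S(i)$. The field $F_S$ is totally real and abelian, of degree $\ell=2\cdot41^{|S|}$. As the discriminants are coprime,
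\begin{equation}\label{eq:tensor}
 \OO_{F_S}=\Z[\sqrt3]\otimes\bigotimes_{s\in S}\OO_{F_{(s)}},\qquad
 \OO_{K_S}=\Z[\mu_{12}]\otimes\bigotimes_{s\in S}\OO_{F_{(s)}}.
\end{equation}
The purpose of $\sqrt3$ is to make $K_S/F_S$ unramified at every finite prime, as $\Q(\mu_{12})/\Q(\sqrt3)$ is.

The \emph{standard basis} $e_1,\dots,e_\ell$ of $\OO_{K_S}$ over $\Z[i]$ consists of the products of $1$ or $e(1/3)$ with one Gaussian period from each $F_{(s)}$. All conjugates of the $e_j$ have modulus at most $A=\prod_{s\in S}P_s$. The $\ell$ embeddings $\sigma$ of $K_S$ that fix $i$ commute with complex conjugation, and they identify $K_S\otimes_{\Q(i)}\C$ with $\C^\ell$. Since $|\det(\sigma e_j)|\ge1$, Cramer's rule gives
\begin{equation}\label{eq:cramer}
 \max_j|c_j|\le \ell!\,A^\ell\max_\sigma\Big|\sum_j c_j\,\sigma e_j\Big|\qquad(c_j\in\C).
\end{equation}

We call $S$ \emph{admissible} if every prime ideal of $F_S$ has norm at least $2^{20}$. We call a set $T\subseteq\{1,\dots,J\}$ \emph{small} if $|T|\le40$; this includes the empty set.

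\begin{definition}
Let $\tau:\OO_{K_S}\to\Q(i)/\Z[i]$ be $\Z[i]$-linear. For $k\in\Z[i]$ let $\tau_k=\Re(k\tau)$, a character $\OO_{K_S}\to\R/\Z$. The ring $\OO_{F_S}$ acts on characters by $(a\chi)(x)=\chi(ax)$. We say that $\tau$ is \emph{spread} if $|\OO_{F_S}\tau_k|\ge q^{40}$ whenever $\tau_k$ has prime order $q$.
\end{definition}

\begin{proposition}[Choice of field]\label{prop:field}
There are primes $P_1,\dots,P_J$ as above, with $J$ and every $\log P_s$ at most $L^{O(1)}$, and a family $\mathcal S$ of at most $L^{O(1)}$ admissible sets, each of size $O(\log L)$, with the following property.

Suppose that for each small $T$ we are given a number $q_T$ which is a product of at most $2\cdot41^{40}$ positive integers, each at most $Q^2$. Then there is $S\in\mathcal S$ for which every $\Z[i]$-linear map $\tau:\OO_{K_S}\to\Q(i)/\Z[i]$ satisfying
\[
 q_T\,\tau(\OO_{K_T})=0\quad\text{for all small }T\subseteq S
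\]
is spread.
\end{proposition}

For $S\in\mathcal S$, both $\ell$ and $\log A$ are at most $L^{O(1)}$.

\begin{proposition}[Sampling]\label{prop:sample}
Let $S\in\mathcal S$ and $K=K_S$. There are pairwise coprime $\alpha_1,\dots,\alpha_m\in\OO_K$, with $m\le L^{O(1)}$, whose conjugates have modulus at most $\exp(L^{O(1)})$ and whose absolute norms have no prime factor up to $Q^2$. There is also a set $Z_S$ of at most $p^{-1}L^{O(1)}$ products of distinct rotations $\zeta_j=\alpha_j/\bar{\alpha_j}$, such that the following holds.

Let $\lambda:K\to\C$ be $\Q(i)$-linear with $|\lambda(e_j)|\le4AQ$ for all $j$. Let $\tau$ be spread, with each $\tau(e_j)$ of order at most $Q^2$. Then
\[
 \lambda(\zeta)+\tau[\zeta]\in U\quad\text{for some }\zeta\in Z_S.
\]
Here $\tau[\zeta]$ is the value of $\tau$ at the residue of $\zeta$ in $\OO_K/n\OO_K$, where $n$ is the order of $\tau$.
\end{proposition}

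The residue makes sense because every prime factor of $n$ is at most $Q^2$.

\subsection{The deduction}

\begin{proof}[Proof of Theorem \ref{thm:main} given these results]
Let $\mathcal A\subseteq\C$ consist of
\begin{itemize}
\item the standard basis of $\OO_{K_T}$, for each small $T$;
\item for each $S\in\mathcal S$, the standard basis $e_1,\dots,e_\ell$ of $\OO_{K_S}$ and the products $\zeta_je_k$, with $\zeta_j$ from Proposition \ref{prop:sample}.
\end{itemize}
Then $|\mathcal A|\le L^{O(1)}$. Write each $a\in\mathcal A$ as $\lceil|a|\rceil(u_a+u_a')$, where $u_a$ and $u_a'$ are rotations. Put $R=\exp(L^{C'})$ for a large absolute constant $C'$, and take
\[
 \Theta=\bigcup_{a\in\mathcal A}\big(u_a\Theta_R\cup u_a'\Theta_R\big)\ \cup\ \bigcup_{S\in\mathcal S}Z_S.
\]
This set has at most $p^{-1}L^{O(1)}$ elements. Suppose that it misses $z$.

For $a\in\mathcal A$, the set $\Theta_R$ misses both $u_az$ and $u_a'z$. By Lemma \ref{lem:rat},
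\begin{equation}\label{eq:split}
 az=y_a+r_a,\qquad |y_a|\le2\lceil|a|\rceil Q,\qquad r_a\in\frac{D}{q_a}\Z[i],\qquad 1\le q_a\le Q^2.
\end{equation}
For small $T$, let $q_T$ be the product of the $q_a$ over the standard basis of $\OO_{K_T}$. Take the set $S$ given by Proposition \ref{prop:field}, and write $K=K_S$. Let $r:K\to\Q(i)$ be the $\Q(i)$-linear map with $r(e_j)=r_{e_j}$ for all $j$. For $x\in K$ put
\[
 \lambda(x)=xz-r(x),\qquad \tau(x)=r(x)\bmod\Z[i].
\]

We claim that $r(a)=r_a$ if $a$ is one of the $\zeta_je_k$ belonging to $S$, or a standard basis element for a small $T\subseteq S$. In both cases, multiplying by the norm of $\alpha_j$ if necessary and using \eqref{eq:cramer}, we find a relation $c_0a=\sum_jc_je_j$. Here $c_0\ne0$, and the $c_j$ are Gaussian integers of modulus at most $\exp(L^{O(1)})$. Then
\[
 c_0r_a-\sum_jc_jr_{e_j}=-c_0y_a+\sum_jc_jy_{e_j}.
\]
The left side lies in $\frac Dq\Z[i]$ for some $q\le Q^{2\ell+2}$, and the right side has modulus at most $\exp(L^{O(1)})$. These bounds do not involve $C'$. So if $C'$ is large enough both sides vanish, proving the claim.

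It follows that $q_T\tau(\OO_{K_T})=0$ for every small $T\subseteq S$. Hence the restriction of $\tau$ to $\OO_K$ is spread. The other hypotheses of Proposition \ref{prop:sample} follow from \eqref{eq:split}, so $\lambda(\zeta)+\tau[\zeta]\in U$ for some $\zeta\in Z_S$.

It remains to check that $\tau[\zeta]=\tau(\zeta)$. Consider the fractional ideal $I=\OO_K+\sum_j\zeta_j\OO_K$. At any prime of $K$ at most one $\zeta_j$ has negative valuation, as the $\bar{\alpha_j}$ are pairwise coprime. Therefore $\zeta\in I$. By the claim, $\tau(I)$ is annihilated by an integer with no prime factor above $Q^2$.

Let $n$ be the order of $\tau$ on $\OO_K$, and let $\beta\in\OO_K$ represent $\zeta$ modulo $n$. Let $c$ be the product of the absolute norms of the $\alpha_j$. Then $c(\zeta-\beta)\in n\OO_K$, so $c\,\tau(\zeta-\beta)=0$. But $c$ has no prime factor up to $Q^2$, so multiplication by $c$ is injective on $\tau(I)$. Thus $\tau(\zeta)=\tau(\beta)=\tau[\zeta]$.

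We conclude that $\zeta z=\lambda(\zeta)+r(\zeta)\in U$, a contradiction.
\end{proof}

\section{Proof of the rationality lemma}
\label{sec:rat}

Throughout this section,
\[
 \PP=1+2i,\qquad \vartheta=\bar\PP/\PP,\qquad \eta=1/1000,\qquad w=\lceil20L/\eta\rceil.
\]
In particular $5^{\eta w}\ge\delta^{-32}$. We first show that few points are missed, without saying which. One further rotation then forces them to be nearly rational.

\subsection{A mixing set}

\begin{lemma}\label{lem:mix}
There are a Gaussian integer $\Delta$ coprime to $5$, with $\log|\Delta|\ll w\log w$, and a random rotation $\gamma$, such that $\Delta\gamma$ is always a Gaussian integer coprime to $5$, and
\[
 \Prob(\gamma\equiv\gamma'\bmod\PP^w)\le5^{-(1-\eta)w}
\]
for an independent copy $\gamma'$ of $\gamma$.
\end{lemma}
\begin{proof}
Put $\kappa=4/\eta$. Let $\Pi$ contain one Gaussian prime above each rational prime $q\equiv1\pmod4$ with $5<q\le w^\kappa$. Then $|\Pi|\ge w^{\kappa-1}$. Let $k$ be the largest integer with $w^{\kappa k}\le5^{w-1}$.

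Suppose that $\alpha,\alpha'$ are products of $k$ elements of $\Pi$, and that $\alpha/\bar\alpha\equiv\alpha'/\bar{\alpha'}\bmod\PP^w$. Then $5^w$ divides the imaginary part of $\alpha\bar{\alpha'}$, which must therefore be zero. By unique factorization, the two products have the same factors.

For a character $\psi$ of $G=(\Z[i]/\PP^w)^\times$, let $M(\psi)=\E_{\alpha\in\Pi}\,\psi(\alpha/\bar\alpha)$. By orthogonality, and since $k\le w$,
\[
 \sum_\psi|M(\psi)|^{2k}\le\frac{5^w\,k!}{|\Pi|^k}\le5^ww^{-(\kappa-2)k}\le5w^\kappa\,5^{2w/\kappa}.
\]
As $k=o(w)$, at most $5^{3w/\kappa}$ characters have $|M(\psi)|>1/2$.

Choose $\alpha_1,\dots,\alpha_{6w}\in\Pi$ independently at random. Put $\Delta=\prod_j\bar{\alpha_j}$, and let $\gamma$ be the product of the $\alpha_j/\bar{\alpha_j}$ over a uniformly random set of indices. If $|M(\psi)|\le1/2$, the mean of $|\E_\gamma\psi(\gamma)|^2$ over the choice of the $\alpha_j$ is
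\[
 \Big(\frac{1+\Re M(\psi)}2\Big)^{6w}\le(3/4)^{6w}\le5^{-w}.
\]
The collision probability is $|G|^{-1}\sum_\psi|\E_\gamma\psi(\gamma)|^2$. Its mean is thus at most $(5^{3w/\kappa}+1)/|G|\le5^{-(1-\eta)w}$, and we fix a choice that achieves this.
\end{proof}

\subsection{Few points are missed}

Choose a positive integer $M\ll\log w$ with $|\Delta|^2\le5^{\eta Mw}$, and put $D_0=\Delta\PP^{Mw}$. Then $\log|D_0|\ll L\log L$.

\begin{lemma}\label{lem:few}
There are a set $\Theta_0\subseteq\Q(i)$ of $O(p^{-1}\log|D_0|)$ rotations and a set $\mathcal B\subseteq\Z[i]/D_0\Z[i]$ with $|\mathcal B|\le|D_0|^{11\eta}$, such that every point missed by $\Theta_0$ is within distance $1$ of a Gaussian integer whose residue lies in $\mathcal B$.
\end{lemma}
\begin{proof}
For $1\le s\le M$ let $\Omega_s$ be the set of $z\in\C$ such that
\[
 \big|\E_\gamma\,e\big(\Re(k\vartheta^{sw}\gamma z)\big)\big|>\delta^6
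\]
for some $k\in\Z[i]$ with $0<|k|\le\delta^{-2}$. It is periodic under $\Delta\PP^{sw}\Z[i]$.

Put $U'=V+B_{\delta/2}(0)$. Smoothing the indicator function of $V+B_{\delta/4}(0)$ gives a periodic $\varphi$ with $1_V\le\varphi\le1_{U'}$ and $|\widehat\varphi(k)|\ll\min(1,(\delta|k|)^{-6})$. Its mean is at least $p$. Expanding it in a Fourier series, we get
\begin{equation}\label{eq:hit}
 \Prob_\gamma(\vartheta^{sw}\gamma z\in U')\ge p-O(\delta^2)\ge p/2\qquad(z\notin\Omega_s).
\end{equation}

Now fix any $z$, and replace it by $z+\Delta\PP^{(s-1)w}u$ with $u$ uniform modulo $\PP^w$. This adds $\Re(ku\Delta\gamma\bar\PP^{sw}/\PP^w)$ to the phase. By orthogonality in $u$, the mean square of the exponential sum is at most $\Prob(k\gamma\equiv k\gamma'\bmod\PP^w)$. If $\PP^j$ exactly divides $k$, then Cauchy--Schwarz bounds this by $5^j\le|k|^2$ times the collision probability in Lemma \ref{lem:mix}. Markov's inequality and a sum over $k$ give
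\[
 \Prob_u\big(z+\Delta\PP^{(s-1)w}u\in\Omega_s\big)\ll\delta^{-4}\cdot\delta^{-12}\cdot\delta^{-4}\cdot5^{-(1-\eta)w}.
\]
So this probability is at most $5^{-(1-2\eta)w}$. The translations used here preserve $\Omega_1,\dots,\Omega_{s-1}$. Removing the largest index each time, we deduce that any $j$ of the sets $\Omega_s$ have intersection of density at most $5^{-(1-2\eta)wj}$.

The torus $\C/D_0\Z[i]$ has area $|D_0|^2\le5^{(1+\eta)Mw}$. Its points that lie in at least $(1-\eta)M$ of the $\Omega_s$ therefore have total area at most
\[
 2^M\,5^{(1+\eta)Mw-(1-2\eta)(1-\eta)Mw}\le5^{5\eta Mw}\le|D_0|^{10\eta}.
\]
By \eqref{eq:hit}, the rotation $\vartheta^{sw}\gamma$, with $s$ uniform, sends any other point into $U'$ with probability at least $\eta p/2$. Take $\lceil4(\eta p)^{-1}\log|D_0|\rceil$ independent samples of this rotation. For some outcome $\Theta_0$, the points of the torus that no sample sends into $U'$ have area at most $|D_0|^{10\eta}+1$.

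If $\Theta_0$ misses $z$, then the whole disc $B_{\delta/2}(z)$ consists of such points. Hence the number of residues within distance $1$ of a missed point is $O(\delta^{-2}|D_0|^{10\eta})$, which is at most $|D_0|^{11\eta}$.
\end{proof}

\subsection{One more rotation}

Put $Q_0=|D_0|^{1/20}$.

\begin{lemma}\label{lem:one}
There is a rotation $\zeta\in\Q(i)$ such that every point missed by $\Theta_1=\Theta_0\cup\zeta\Theta_0$ is within distance $Q_0$ of $\frac{D_0}q\Z[i]$ for some $1\le q\le Q_0$.
\end{lemma}
\begin{proof}
Write $[x]$ for the distance from $x$ to $D_0\Z[i]$, and put $H=|\mathcal B|^2+1$. Say that $n\in\{1,\dots,H\}$ \emph{solves} a pair $(b,b')\in\mathcal B^2$ if
\[
 [\,n(b-b')+i(b+b')\,]\le4H.
\]
There are fewer than $H$ pairs, so some $n$ is not the unique solution of any pair. Fix this $n$, and let $\zeta=(n+i)/(n-i)$.

Suppose that $\Theta_0$ misses both $z$ and $\zeta z$, and let $b,b'\in\mathcal B$ be within distance $1$ of them modulo $D_0$. The identity $(n+i)z=(n-i)\zeta z$ shows that $n$ solves $(b,b')$. So this pair has another solution $n'$. Put $h=|n-n'|$. Subtracting the two inequalities gives $[h(b-b')]\le8H$. Multiplying the inequality for $n$ by $h$ then gives $[h(b+b')]\le12H^2$. Hence $[2hb]\le20H^2$ and $[2hz]\le22H^2$. So $z$ is within $11H^2$ of $\frac{D_0}{2h}\Z[i]$. Finally, $2h\le11H^2\le44|D_0|^{44\eta}\le Q_0$.
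\end{proof}

\subsection{Enlarging the period}

The last step resembles the induction in \cite[Section 5.3]{manners}.

\begin{proof}[Proof of Lemma \ref{lem:rat}]
Let $v$ be the largest integer with $|\PP|^v\le|D_0|^{1/2}$. Let $t\ge0$ be least such that $D=D_0\PP^{tv}$ has $|D|\ge R$. Put
\[
 Q=Q_0^2,\qquad \Theta_R=\bigcup_{j=0}^t\vartheta^{jv}\Theta_1.
\]
As $t\ll1+\log R/\log|D_0|$, the set $\Theta_R$ has the required size.

Suppose that it misses $z$. By Lemma \ref{lem:one}, each $\vartheta^{jv}z$ is within $Q_0$ of some $r_j\in\frac{D_0}{q_j}\Z[i]$, where $q_j\le Q_0$. The difference $\vartheta^vr_j-r_{j+1}$ has modulus at most $2Q_0$. It lies in $D_0(q_jq_{j+1}\PP^v)^{-1}\Z[i]$, whose non-zero elements have modulus at least $|D_0|^{2/5}>2Q_0$. So it vanishes, and $r_t=\vartheta^{tv}r_0$. Thus $q_0q_tr_0/D_0$ is a Gaussian integer which remains integral on multiplication by $(\bar\PP/\PP)^{tv}$. It is therefore divisible by $\PP^{tv}$, and $r_0\in\frac D{q_0q_t}\Z[i]$.
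\end{proof}

\section{Choosing a field}
\label{sec:field}

We use the following consequence of the effective Chebotarev theorem of Lagarias and Odlyzko \cite[Theorem 1.3]{lo}. Let a Galois extension of $\Q$ have degree $d>1$ and discriminant $\mathfrak d$, and let $\log x\ge10d(\log|\mathfrak d|)^2$. Then the number of primes up to $x$ that split completely in it is at most
\[
 \frac2d\operatorname{Li}(x)+O\big(xe^{-c\sqrt{(\log x)/d}}\big),
\]
where $c>0$ is absolute. The factor $2$ allows for an exceptional zero.

\begin{lemma}\label{lem:inert}
Let $J=\lceil20\log Q\rceil$. There are distinct primes $P_1,\dots,P_J\le\exp((\log Q)^3)$, congruent to $1$ modulo $41$, such that every prime $q\le Q^2$ is inert in at least half of the fields $F_{(s)}$.
\end{lemma}
\begin{proof}
Choose the $P_s$ independently and uniformly from the primes congruent to $1$ modulo $41$ up to $x=\exp((\log Q)^3)$. There are $(1+o(1))\operatorname{Li}(x)/40$ of these, so the $P_s$ are distinct with probability $1-o(1)$.

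A prime $q\ne P_s$ fails to be inert in $F_{(s)}$ exactly when it is a $41$st power modulo $P_s$. In that case $P_s$ splits completely in $\Q(\mu_{41},q^{1/41})$, a field of degree $40\cdot41$ and discriminant at most $(2q)^{O(1)}$. For $q\le Q^2$ this has probability at most $2/41+o(1)<1/4$. By Hoeffding's inequality, a given $q$ violates the conclusion with probability at most $e^{-J/8}\le Q^{-5/2}$. Now sum over $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:field}]
Take the primes of Lemma \ref{lem:inert}. Say that $S$ \emph{suits} a system $(q_T)$ if each prime $q$ that is less than $2^{20}$, or that divides $q_T$ for some small $T\subseteq S$, is inert in $F_{(s)}$ for some $s\in S$. Such an $S$ is admissible.

Fix a system $(q_T)$. Let $b=\lceil2\log_2\log Q\rceil$, and let $S=\{s_1,\dots,s_b\}$ with the $s_j$ independent and uniform. Condition on at most $40$ of the $s_j$, forming a set $T$. There are $O(\log Q)$ primes which are less than $2^{20}$ or divide $q_T$, and all are at most $Q^2$. Each is inert in one of the remaining fields, except with probability at most $2^{40-b}$. So $S$ fails to suit the system with probability $O(b^{40}2^{-b}\log Q)$, which is less than $1/2$.

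There are at most $\exp(O(J^{40}\log Q))$ systems. Hence some family of $O(J^{40}\log Q)$ such sets contains a set suiting each system. Let $\mathcal S$ consist of its admissible members.

Now let $S$ suit $(q_T)$, and let $\tau$ be as in the proposition. Write $F=F_S$ and $K=K_S$, and suppose that $\chi=\tau_k$ has prime order $q$.

If $q$ is inert in some $F_{(s)}$ with $s\in S$, then $\OO_F\chi$ is a non-zero vector space over $\OO_{F_{(s)}}/q\OO_{F_{(s)}}$. So it has at least $q^{41}$ elements.

Otherwise $q\nmid q_T$ for every small $T\subseteq S$. On $\OO_{K_T}$ the character $\chi$ is annihilated by both $q$ and $q_T$, so it vanishes there. Let $\ff\subseteq\OO_F$ be the annihilator of $\chi$. Suppose that the $\F_q$-algebra $\OO_F/\ff\cong\OO_F\chi$ has dimension less than $40$. Starting from $T=\emptyset$, add an element of $S$ to $T$ whenever this enlarges the image of $\OO_{F_T}$ in $\OO_F/\ff$. The process stops at a small set $T$. The image is then everything, by \eqref{eq:tensor}. So $\OO_F=\OO_{F_T}+\ff$, and multiplying by $\Z[\mu_{12}]$ gives
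\[
 \OO_K=\OO_{K_T}+\ff\OO_K.
\]
Since $\chi$ vanishes on both summands, it is trivial, a contradiction. Hence $\tau$ is spread.
\end{proof}

\section{Covering the rational obstructions}
\label{sec:sample}

Fix $S\in\mathcal S$, and write $F=F_S$, $K=K_S$ and $\OO=\OO_K$. For a non-zero ideal $\ff$ of $\OO_F$ put
\[
 G(\ff)=\{\beta/\bar\beta \,:\, \beta\in(\OO/\ff\OO)^\times\}.
\]
This group is the circle modulo $\ff$. We first prove Proposition \ref{prop:sample} in a model where $\zeta$ is replaced by a Haar-random element of a compact group, and then imitate that element by actual rotations.

\subsection{The random model}

The next estimate is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:kloost}
Let $\fp$ be a prime ideal of $\OO_F$ of norm $N$, and let $a\ge1$. Let $\chi:\OO/\fp^a\OO\to\R/\Z$ be a character that does not vanish on $\fp^{a-1}\OO$. Then
\[
 \big|\E_{g\in G(\fp^a)}\,e(\chi(g))\big|\le4N^{-a/5}.
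\]
\end{lemma}

\begin{lemma}\label{lem:model}
Let $\tau$ be spread, of order $n$, and let $\lambda:\C^\ell\to\C$ be $\C$-linear. If $(\xi,g)$ is Haar-distributed in $(S^1)^\ell\times G(n\OO_F)$, then
\[
 \Prob\big(\lambda(\xi)+\tau(g)\in V\big)\ge p/3.
\]
\end{lemma}
\begin{proof}
Suppose that $\tau_k$ has order $t$. Let $\ff\subseteq\OO_F$ be its annihilator, so that the module $B=\OO_F\tau_k$ has size equal to the norm $N(\ff)$.

We claim that $|B|\ge t^{40}$. Let $q^j$ exactly divide $t$, where $q$ is prime and $j\ge1$, and let $B_q$ be the $q$-primary part of $B$. Then $q^{j-1}B_q=\OO_F\tau_{tk/q}$, which has at least $q^{40}$ elements as $\tau$ is spread. Each of the $j$ quotients $q^aB_q/q^{a+1}B_q$ with $0\le a<j$ maps onto it. So $|B_q|\ge q^{40j}$, proving the claim.

The residue of $g$ modulo $\ff$ is uniform in $G(\ff)$. By the Chinese remainder theorem, $\E\,e(\tau_k(g))$ is a product of the sums in Lemma \ref{lem:kloost}, one for each prime power exactly dividing $\ff$. Admissibility gives $4N^{-a/5}\le N^{-a/10}$ for each factor. Therefore
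\[
 |\E\,e(\tau_k(g))|\le N(\ff)^{-1/10}\le t^{-4}.
\]

The image of $\tau$ is $\nu^{-1}\Z[i]/\Z[i]$ for some $\nu\in\Z[i]$. Its characters are $x\mapsto\Re(kx)$ with $k\in\Z[i]/\nu\Z[i]$, and at most $t^2$ of them have order $t$. By Fourier inversion, $\tau(g)$ takes each value in the image with probability at least
\[
 |\nu|^{-2}\Big(1-\sum_{t\ge2}t^{-2}\Big)\ge\tfrac13|\nu|^{-2}.
\]
The variable $\lambda(\xi)$ is independent of $g$. Its law is invariant under rotation, so it is a mixture of uniform distributions on circles about the origin. The result now follows from the definition of thickness.
\end{proof}

\subsection{Random rotations with rough denominators}

Extend each $\lambda$ in Proposition \ref{prop:sample} to a $\C$-linear functional on $\C^\ell$, with the supremum norm on $\C^\ell$. By \eqref{eq:cramer}, its operator norm is at most $\exp(L^{O(1)})$. There are at most $Q^{6\ell}$ possibilities for $\tau$, each of order at most $Q^{2\ell}$. So we may fix $X\le L^{O(1)}$, with $X\ge\max(L,4\ell^2,\log A,2\ell\log Q)$, and a list $\mathcal L$ of at most $e^X$ pairs $(\lambda',\tau)$, such that:
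\begin{itemize}
\item in each listed pair, $\lambda'$ has norm at most $e^X$, and $\tau$ is spread and of order at most $e^X$;
\item for each pair $(\lambda,\tau)$ allowed in the proposition, there is $(\lambda',\tau)\in\mathcal L$ with $\lambda-\lambda'$ of norm at most $\delta/2$.
\end{itemize}
Put
\[
 Y=e^{10X},\qquad h=\lceil100X\rceil,\qquad W=\lceil Y^{3h}\rceil.
\]
Call $\alpha\in\OO$ \emph{rough} if it is a unit modulo every rational prime up to $Y$. A \emph{box} is a set of $W^{2\ell}$ elements of $\OO$, obtained by letting each coordinate in the $\Z$-basis $e_1,ie_1,\dots,e_\ell,ie_\ell$ run over $W$ consecutive integers. The proof of the following lemma is also in Appendix \ref{app}.

\begin{lemma}\label{lem:sieve}
At least a proportion $Y^{-1/2}$ of any box is rough. For every $n\le Y$, the residue modulo $n$ of a uniformly random rough element of the box is within $1/Y$, in total variation, of the uniform distribution on $(\OO/n\OO)^\times$.
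\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:sample}]
Choose $x\in\C^\ell$ with independent coordinates, each uniform on the circle of radius $Y^3W$. Round its real coordinates in the above $\Z$-basis down to integers, and take the box with this element as its lowest corner. Let $\alpha$ be a uniformly random rough element of that box. Then $|\sigma\alpha-x_\sigma|\le2\ell AW\le YW$ for every $\sigma$. So the conjugates of $\alpha$ have modulus at most $\exp(X^{O(1)})$. Also $\alpha/\bar\alpha$ is within $1/Y$ of the point $\xi=(x_\sigma/\bar{x_\sigma})_\sigma$, which is Haar-distributed in $(S^1)^\ell$.

Let $m=\lceil10X\rceil$, and let $\alpha_1,\dots,\alpha_m$ be independent copies of $\alpha$. Each $\alpha_j$ has at most $X^{O(1)}$ prime ideal factors, all lying above rational primes greater than $Y$. Such an ideal contains at most a proportion $2/Y$ of any box, as one sees by varying a coordinate whose basis element is not in the ideal. By Lemma \ref{lem:sieve}, the $\alpha_j$ are pairwise coprime except with probability $O(m^2X^{O(1)}Y^{-1/2})=o(1)$.

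Fix $(\lambda',\tau)\in\mathcal L$, and let $n$ be the order of $\tau$. Applying Lemma \ref{lem:sieve} conditionally on $x$, we can couple the $\zeta_j=\alpha_j/\bar{\alpha_j}$ with independent Haar elements $(\xi_j,g_j)$ of $(S^1)^\ell\times G(n\OO_F)$. Each $\zeta_j$ is within $1/Y$ of $\xi_j$, and $\zeta_j\equiv g_j\bmod n$ for all $j$ except with probability $m/Y$.

For non-empty $I\subseteq\{1,\dots,m\}$ write $\zeta_I,\xi_I,g_I$ for the products over $I$. The $2^m-1$ variables $(\xi_I,g_I)$ are Haar-distributed and pairwise independent. By Lemma \ref{lem:model} and Chebyshev's inequality, a proportion at least $p/6$ of them satisfy $\lambda'(\xi_I)+\tau(g_I)\in V$, except with probability
\[
 \frac{12}{p(2^m-1)}\le e^{-5X}.
\]
Moreover $|\lambda'(\zeta_I)-\lambda'(\xi_I)|\le e^Xm/Y<\delta/2$. So, except with probability $m/Y+e^{-5X}$, a proportion at least $p/6$ of the sets $I$ satisfy
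\begin{equation}\label{eq:good}
 \lambda'(\zeta_I)+\tau[\zeta_I]\in V+B_{\delta/2}(0).
\end{equation}

By the union bound, we can fix pairwise coprime $\alpha_1,\dots,\alpha_m$ for which this holds for every pair in $\mathcal L$. Let $Z_S$ consist of $\lceil12X/p\rceil$ independent random products $\zeta_I$. For a given pair, they all fail \eqref{eq:good} with probability at most $e^{-2X}$. So some choice of $Z_S$ contains a solution of \eqref{eq:good} for every pair in $\mathcal L$.

Every $\zeta_I$ has norm $1$ in $\C^\ell$, so replacing $\lambda'$ by $\lambda$ moves the left side of \eqref{eq:good} by at most $\delta/2$. This gives $\lambda(\zeta_I)+\tau[\zeta_I]\in U$. Finally, roughness gives the condition on the norms of the $\alpha_j$, since $Y\ge Q^2$.
\end{proof}

\appendix

\section{Proofs of auxiliary results}
\label{app}

\subsection{Exponential sums on the circle}

We use Kloosterman's fourth moment argument for $a=1$, and stationary phase for $a\ge2$.

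\begin{proof}[Proof of Lemma \ref{lem:kloost}]
As $\fp$ is unramified in $K$, the ring $\OO/\fp^a\OO$ has a basis $1,\omega$ over $\OO_F/\fp^a$ with $\omega-\bar\omega$ a unit. The group $G=G(\fp^a)$ is the full group of elements of norm one, and it has order $N^{a-1}(N\pm1)$. Let $\Sigma$ be the average to be estimated.

Suppose first that $a=1$. Then $G$ is a conic, containing no line, in the plane $\OO/\fp\OO$ over $\OO_F/\fp$. If $v\ne0$ and both $g$ and $v-g$ lie in $G$, then $g$ is on the line $v\bar g+\bar vg=v\bar v$. So $v$ has at most two representations as a sum of two elements of $G$. Counting $v=0$ separately, the equation $g_1+g_2=g_3+g_4$ has at most $3|G|^2$ solutions in $G$.

The $|G|$ characters $x\mapsto\chi(gx)$ are distinct, and each has average $\Sigma$. Summing fourth powers over all $N^2$ characters gives $|G|\,|\Sigma|^4\le3N^2|G|^{-2}$. Hence $|\Sigma|^4\le24/N$, which suffices.

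Now let $a\ge2$, and put $b=\lfloor a/2\rfloor$ and $c=\lceil b/2\rceil$. Then $c\ge a/5$. The elements $1+y$ with $y\in(\omega-\bar\omega)\fp^{a-b}$ form a subgroup of $G$, isomorphic to the additive group of these $y$. Averaging over this subgroup shows that $|\Sigma|$ is at most the probability that the residue of $g$ lies in
\[
 \mathcal M=\{v\in\OO/\fp^b\OO \,:\, \chi(v(\omega-\bar\omega)\fp^{a-b})=0\}.
\]
This is a module over $\OO_F/\fp^b$. By the hypothesis on $\chi$, it does not contain $\fp^{b-1}\OO/\fp^b\OO$.

If $\mathcal M$ contains no element of norm one, then $\Sigma=0$. Otherwise let $g_0$ be such an element, so that $g_0,g_0\omega$ is a basis. Any submodule strictly larger than the span of $g_0$ contains $\fp^{b-1}\OO/\fp^b\OO$. So $\mathcal M$ equals that span. Its elements of norm one are the $ug_0$ with $u^2\equiv1\bmod\fp^b$, and this congruence forces $u\equiv\pm1\bmod\fp^c$. Therefore
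\[
 |\Sigma|\le2/|G(\fp^c)|\le4N^{-c}\le4N^{-a/5}.\qedhere
\]
\end{proof}

\subsection{Rough elements of a box}

This is Brun's pure sieve.

\begin{proof}[Proof of Lemma \ref{lem:sieve}]
Fix $n\le Y$ and a unit $\beta$ modulo $n$. For a prime $q\le Y$ not dividing $n$, let $\omega_q$ be the proportion of non-units in $\OO/q\OO$. Then $1-\omega_q\ge(1-1/q)^{2\ell}$. By Mertens's estimates, and since $2\ell\le\sqrt X$,
\[
 \sum_q\omega_q\le X,\qquad \varpi:=\prod_q(1-\omega_q)\ge(O(\log Y))^{-2\ell}\ge2Y^{-1/2}.
\]

Count the rough elements of the box that are congruent to $\beta$ modulo $n$ by inclusion--exclusion over these primes. Truncating at depths $h-1$ and $h$ gives upper and lower bounds. There are at most $Y^{h+1}$ terms, each involving a modulus at most $Y^{h+1}$. To such a modulus, the box is within $2\ell Y^{h+1}/W$ of uniform in total variation. So replacing each term by its value for the uniform distribution changes the proportion by at most
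\[
 2\ell Y^{2h+2}/W\le n^{-2\ell}Y^{-30}.
\]
After this replacement the conditions at different primes are independent. The two truncated sums then lie on either side of $n^{-2\ell}\varpi$, and they differ by at most $n^{-2\ell}X^h/h!\le n^{-2\ell}Y^{-30}$.

The required proportion is thus $n^{-2\ell}(\varpi+O(Y^{-30}))$, uniformly in $\beta$. Taking $n=1$ gives the first assertion, and comparing different $\beta$ gives the second.
\end{proof}

\begin{thebibliography}{BLMV09}

\bibitem[A+26]{remarks}
N.~Alon, T.~F.~Bloom, W.~T.~Gowers, D.~Litt, W.~Sawin, A.~Shankar, J.~Tsimerman, V.~Wang and M.~M.~Wood, \emph{Remarks on the disproof of the unit distance conjecture}, preprint, 2026.

\bibitem[BLMV09]{blmv}
J.~Bourgain, E.~Lindenstrauss, P.~Michel and A.~Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1705--1722.

\bibitem[ER65]{er}
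P.~Erd\H{o}s and A.~R\'enyi, \emph{Probabilistic methods in group theory}, J. Analyse Math. \textbf{14} (1965), 127--138.

\bibitem[Gre]{green}
B.~Green, \emph{100 open problems}, manuscript.

\bibitem[Hos95]{host}
B.~Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995), 419--428.

\bibitem[IKM08]{ikm}
A.~Iosevich, M.~N.~Kolountzakis and M.~Matolcsi, \emph{Covering the plane by rotations of a lattice arrangement of disks}, Contemp. Math. \textbf{455} (2008), 249--253.

\bibitem[KL25]{kl}
N.~Kravitz and J.~Leng, \emph{Quantitative pyjama}, arXiv:2510.17744.

\bibitem[LO77]{lo}
J.~C.~Lagarias and A.~M.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields (A.~Fr\"ohlich, ed.), Academic Press, 1977, 409--464.

\bibitem[Li26]{li}
S.~Li, \emph{Quasipolynomial pyjamas}, arXiv:2611.26622.

\bibitem[MMR13]{mmr}
R.~D.~Malikiosis, M.~Matolcsi and I.~Z.~Ruzsa, \emph{A note on the pyjama problem}, European J. Combin. \textbf{34} (2013), 1071--1077.

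\bibitem[Man15]{manners}
F.~Manners, \emph{A solution to the pyjama problem}, Invent. Math. \textbf{202} (2015), 239--270.

\end{thebibliography}

\end{document}
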